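\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\diag}{diag}

\title{Flexibility of Lyapunov spectra with respect to two classes of measures\\ on tori of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a hyperbolic automorphism of $\T^d$, $d\geq2$. For a smooth volume-preserving Anosov diffeomorphism homotopic to $L$, the topological entropy of $L$ lies between the sum of the positive Lyapunov exponents of the volume and the corresponding sum for the measure of maximal entropy. We prove that any two simple spectra which satisfy these inequalities strictly occur together. For spectra with repeated entries we find a further obstruction. It disproves the weak flexibility conjecture of Bochi, Katok and Rodriguez Hertz for Anosov diffeomorphisms in every dimension $d\geq3$. On $\T^3$ we determine all pairs of spectra that occur.
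\end{abstract}

\tableofcontents

\section{Introduction}

Katok's flexibility program predicts that, within a natural class of smooth systems, dynamical invariants are constrained only by a few general relations. We confirm this prediction for pairs of simple Lyapunov spectra of Anosov diffeomorphisms on tori of all dimensions, and we show that it fails when exponents are allowed to repeat.

\subsection{Lyapunov spectra of Anosov volume-preserving diffeomorphisms}\label{s:setting}

Let $L\in GL(d,\Z)$ be hyperbolic, with unstable and stable subspaces $E^u$ and $E^s$. Let
$\lambda_1\geq\dots\geq\lambda_u>0>\lambda_{u+1}\geq\dots\geq\lambda_d$
be the logarithms of the moduli of its eigenvalues, and put $\Lambda=\lambda_1+\dots+\lambda_u=h_{top}(L)$. We write $\mathcal A(L)$ for the set of $C^\infty$ Anosov diffeomorphisms of $\T^d=\R^d/\Z^d$ which are homotopic to $L$ and preserve the Lebesgue probability measure $\Leb$. A map of the torus and a chosen lift of it are denoted by the same letter.

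By the theorem of Franks and Manning \cite[Theorem 18.6.1]{KH}, for $f\in\mathcal A(L)$ there is a homeomorphism $h_f$ with $h_f-\id$ periodic and $f\circ h_f=h_f\circ L$. The measure of maximal entropy of $f$ is $\nu_f=(h_f)_*\Leb$. Both $\Leb$ and $\nu_f$ are ergodic. Their Lyapunov exponents, listed in non-increasing order, form vectors $\lambda_{abs}(f)$ and $\lambda_{mme}(f)$ in $\R^d$.

Call a list $\xi=(\xi_1\geq\dots\geq\xi_d)$ \textit{admissible} if $\xi_u>0>\xi_{u+1}$ and $\sum\xi_i=0$. Call a list \textit{simple} if its entries are distinct, and let $\Sigma^+\xi$ be the sum of its positive entries. The following facts are classical (see \cite{Bowen,KH}).
\begin{itemize}
\item The lists $\lambda_{abs}(f)$ and $\lambda_{mme}(f)$ are admissible.
\item Pesin's formula, the variational principle and Ruelle's inequality give $\Sigma^+\lambda_{abs}(f)\leq\Lambda\leq\Sigma^+\lambda_{mme}(f)$.
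\item Equality on either side forces $\nu_f=\Leb$, by uniqueness of equilibrium states.
\end{itemize}
Bochi, Katok and Rodriguez Hertz \cite{BKRH} and Erchenko \cite{E} asked whether there are other restrictions.

\begin{question}[Conjecture 1.4 in \cite{BKRH}]\label{q:weak}
Is every non-increasing list of $d$ nonzero numbers with zero sum equal to $\lambda_{abs}(f)$ for some volume-preserving Anosov diffeomorphism $f$ of $\T^d$?
\end{question}

\begin{question}[Problem 1.3 in \cite{BKRH}]\label{q:strong}
Is every admissible $\xi$ with $\Sigma^+\xi\leq\Lambda$ equal to $\lambda_{abs}(f)$ for some $f\in\mathcal A(L)$?
\end{question}

\begin{question}[Question 4 in \cite{E}]\label{q:two}
Is every pair of admissible lists with $\Sigma^+\xi<\Lambda<\Sigma^+\eta$ equal to $(\lambda_{abs}(f),\lambda_{mme}(f))$ for some $f\in\mathcal A(L)$?
\end{question}

The main theorem of \cite{E} answers Question~\ref{q:two} positively for $L\in SL(2,\Z)$. Related results in low dimension concern $C^{1+\alpha}$ diffeomorphisms of $\T^2$ \cite{Cawley,KQ} and expanding maps of the circle \cite{E1,Carlon}. For $d\geq3$, the earlier results that we know of concern the volume alone. When $L$ has simple spectrum, \cite[Theorem 1.5]{BKRH} realizes every simple admissible $\xi$ such that $\xi_1+\dots+\xi_j<\lambda_1+\dots+\lambda_j$ for \textit{all} $j<d$. The maps obtained there have a dominated splitting into lines. On $\T^3$ such a splitting forces the non-strict form of these inequalities \cite[Theorem 1.7]{BKRH}. Carrasco and Saghin \cite{CS} broke the domination and raised the top exponent above its linear value, in the homotopy class of a high power of $L$. They left open whether this can be done for $L$ itself, and whether the top exponent can approach $\Lambda$.

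\subsection{Formulation of the results}

Our main theorem answers Question~\ref{q:two} for simple lists, in every dimension and every homotopy class.

\begin{thmintro}\label{thmA}
Let $L\in GL(d,\Z)$ be hyperbolic, $d\geq2$. For any simple admissible lists $\xi,\eta$ with $\Sigma^+\xi<\Lambda<\Sigma^+\eta$, there is $f\in\mathcal A(L)$ with $\lambda_{abs}(f)=\xi$ and $\lambda_{mme}(f)=\eta$.
\end{thmintro}

In particular, Question~\ref{q:strong} has a positive answer for all simple $\xi$ with $\Sigma^+\xi<\Lambda$, and so do the two questions from \cite{CS}. The next theorem shows that simplicity cannot be dropped.

\begin{thmintro}\label{thmB}
Let $d\geq3$ and $u=d-1$. Let $f$ be a $C^2$ volume-preserving Anosov diffeomorphism homotopic to $L$. Suppose that for $\Leb$ or for $\nu_f$ all positive Lyapunov exponents are equal to the same number $\chi$. Then $\chi\in\{\lambda_1,\dots,\lambda_u\}$, and $\chi$ is a Lyapunov exponent of every ergodic $f$-invariant measure.
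\end{thmintro}

Thus $(\chi,\dots,\chi,-(d-1)\chi)$ is the volume spectrum of such a diffeomorphism of $\T^d$ for at most countably many $\chi>0$, even if $L$ may vary. So Questions~\ref{q:weak}--\ref{q:two}, as stated, have negative answers in every dimension $d\geq3$. In dimension three we obtain the complete picture. Passing to inverses, we may assume there that $u=2$.

\begin{thmintro}\label{thmC}
Let $d=3$ and $u=2$. A pair $(\xi,\eta)$ of admissible lists equals $(\lambda_{abs}(f),\lambda_{mme}(f))$ for some $f\in\mathcal A(L)$ if and only if one of the following holds:
\begin{enumerate}
\item $\xi=\eta$, $\Sigma^+\xi=\Lambda$, and $\xi$ is simple or equal to $(\lambda_1,\lambda_2,\lambda_3)$;
\item $\Sigma^+\xi<\Lambda<\Sigma^+\eta$, and either both lists are simple, or $\xi_1=\eta_1=\lambda_1$, or $\xi_2=\eta_2=\lambda_2$.
\end{enumerate}
\end{thmintro}

All our examples come from one statement about families. Fix an $L$-invariant splitting $\R^d=V\oplus V'$ with $k=\dim V\geq2$. Only $V=\R^d$ is needed for Theorem~\ref{thmA}. Let $\lambda^V\in\R^k$ be the list of exponents of $L|_V$. If $f\in\mathcal A(L)$ and $f-L$ takes values in $V$, then $Df$ preserves $V$ and acts on $\R^d/V$ as $L$ does. So the spectra of $f$ consist of the exponents of $L|_{V'}$ together with the spectra $\lambda^V_{abs}(f)$ and $\lambda^V_{mme}(f)$ of $Df|_V$.

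Let $\mathcal P$ be the set of pairs $p=(\xi,\eta)$ of strictly decreasing lists in $\R^k$ which have the same signs and the same sum as $\lambda^V$, and which satisfy
\[
\xi=\eta\quad\text{if } V\subset E^u \text{ or } V\subset E^s,\qquad\qquad \Sigma^+\xi<\Sigma^+\lambda^V<\Sigma^+\eta\quad\text{otherwise.}
\]
This set is open in its affine hull, and the hull contains $(\lambda^V_{abs}(f),\lambda^V_{mme}(f))$ for every $f$ as above. Indeed, $|\det Df|_V|=|\det L|_V|$. Moreover, if $V\subset E^u$, then $E^u$ is the unstable bundle of $f$ and the unstable Jacobian is $e^\Lambda$, so $\nu_f=\Leb$. The case $V\subset E^s$ is symmetric.

\begin{thmintro}\label{thmD}
For every closed ball $P\subset\mathcal P$ and every $\gamma>0$ there is a smooth family $\{F_p\}_{p\in P}$ in $\mathcal A(L)$ such that $F_p-L$ takes values in $V$ and the map $\Theta(p)=(\lambda^V_{abs}(F_p),\lambda^V_{mme}(F_p))$ is continuous and $\gamma$-close to the identity.
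\end{thmintro}

\begin{proof}[Proof of Theorems~\ref{thmA} and~\ref{thmC}]
Given $p_0\in\mathcal P$, take a ball $P\subset\mathcal P$ with center $p_0$, and let $\gamma$ be its radius. By Brouwer's theorem, $p\mapsto p_0+p-\Theta(p)$ has a fixed point. Hence every element of $\mathcal P$ is realized. For $V=\R^d$ this is Theorem~\ref{thmA}.

Let $d=3$ and $u=2$. The pairs in the first item of Theorem~\ref{thmC} are realized by $L$ or by taking $V=E^u$. If $\xi_i=\eta_i=\lambda_i$ in the second item, then the inequalities force $\lambda_1>\lambda_2$. We then take for $V'$ the eigenline with exponent $\lambda_i$, and for $V$ the sum of the other two eigenlines.

Conversely, suppose that $(\xi,\eta)$ is realized. By Section~\ref{s:setting}, either $\xi=\eta$ and $\Sigma^+\xi=\Lambda$, or both inequalities are strict. In the first case, if $\xi_1=\xi_2=\Lambda/2$, then Theorem~\ref{thmB} gives $\lambda_1=\lambda_2=\Lambda/2$. In the second case, suppose that $\xi_1=\xi_2$. This number is less than $\Lambda/2$, so by Theorem~\ref{thmB} it equals $\lambda_2$ and is an entry of $\eta$. The other positive entry of $\eta$ exceeds $\lambda_1$, so $\eta_2=\lambda_2$. In the same way, $\eta_1=\eta_2$ implies $\xi_1=\eta_1=\lambda_1$.
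\end{proof}

\subsection{Outline of the proof}

\begin{itemize}
\item In Section~\ref{s:I} we prescribe the exponents approximately and over a finite time. For large $n$ we modify $L^n$ by nested shears. The derivative becomes essentially $\diag(e^{n\xi_i})$ on most of the volume, and $\diag(e^{n\eta_i})$ on a tiny set which carries most of the integral of the unstable Jacobian. We insert many small copies of this modification in the base of a tower of height $n$. The main point is that the measure of maximal entropy then weights the parts of the copies by this Jacobian.

The nested shears are the laminates of convex integration with a determinant constraint \cite{MS}. One of them plays the role of the strong twist on a thin strip in \cite{E}. Copies of a model perturbation were placed in a tower in \cite{BKRH}. The topological argument above follows \cite{BKRH,E}.

\item Our maps need not have a dominated splitting inside the unstable or stable bundle. So the true exponents might be far from the finite-time ones, and might be discontinuous in $p$. In Section~\ref{s:II} we exclude both possibilities by one $C^\infty$ random perturbation, made of small rigid motions at a sequence of scales. The $i$-th scale prevents cancellation when two orbit segments of length $2^in^{10}$ are joined. Random perturbations chosen afresh at each iterate were used to stabilize exponents in \cite{LY}. Comparing consecutive dyadic time scales is familiar from quasi-periodic cocycles \cite{GoSch}.

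\item In Section~\ref{s:rigid} we prove Theorem~\ref{thmB}. The invariance principle \cite{Led,AV} and normal forms \cite{KS} produce a $C^1$ invariant foliation with a transverse conformal structure. If its codimension is at least two, we use Liouville's theorem, as in the rigidity theory of quasiconformal Anosov systems \cite{Sad}. In codimension one we adapt an argument of Gan and Shi \cite{GanShi}, which they trace back to Gogolev.
\end{itemize}

\subsection{Further questions}

Theorem~\ref{thmD} covers part of the equality case of Question~\ref{q:strong}. It realizes every simple admissible $\xi$ whose positive entries, or whose negative entries, are those of $L$. This settles Question~\ref{q:strong} for simple lists when $u\in\{1,d-1\}$. We do not know the answers to the following.

\begin{question}
Let $2\leq u\leq d-2$. Is every simple admissible $\xi$ with $\Sigma^+\xi=\Lambda$ realized in $\mathcal A(L)$?
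\end{question}

\begin{question}
For $d\geq4$, exactly which lists with repeated entries are realized in $\mathcal A(L)$?
\end{question}

\section{Construction I}\label{s:I}

Throughout Sections~\ref{s:I} and~\ref{s:II}, the data $L,V,V',P$ of Theorem~\ref{thmD} are fixed. The letters $c,C$ denote positive constants which depend only on these data and may change from line to line. The integer $n$ is even and large, and
\[
K=e^{n^2},\qquad m_0=n^{10}.
\]

Decompose $V$ and $V'$ into invariant subspaces according to the moduli of the eigenvalues of $L$. Choose an inner product in which these subspaces are orthogonal, the cube $[0,1]^d$ has diameter at most $1$, and $\|L|_{E^s}\|,\|L^{-1}|_{E^u}\|\leq\kappa_0<1$. Let $e_1,\dots,e_k$ be an orthonormal basis of $V$ with $e_i$ in the subspace of exponent $\lambda_i^V$. For $\beta\in\R^k$, let $D(\beta)$ be the linear map equal to $\diag(e^{n\beta_i})$ on $V$ and to $L^n$ on $V'$. We write $y=y^u+y^s$ according to $E^u\oplus E^s$.

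Let $\mathcal D$ be the group of $C^\infty$ volume-preserving diffeomorphisms $g$ of $\R^d$ such that $g-\id$ is $\Z^d$-periodic with values in $V$. It acts on $\T^d$. Put
\[
\mathcal G_\rho=\{g\in\mathcal D:\ \sup|g-\id|\leq\rho,\ \sup\|Dg-I\|\leq K^{-3}\}.
\]
For $1\leq l\leq k$ and a linear map $M$ preserving $V$, let $\|M\|_l$ be the norm of $\wedge^l(M|_V)$. If $\mu$ is an ergodic measure of $F\in L\circ\mathcal D$, then
\[
\sigma_{l,m}(F,\mu)=\frac1m\int\log\|DF^m\|_l\,d\mu
\]
converges, as $m\to\infty$, to the sum of the $l$ largest exponents of $DF|_V$.

We first state the result of this section and derive it from the lemmas that follow.

\begin{theorem}\label{t:I}
For every large even $n$ there are a smooth family $\{f_p\}_{p\in P}$ in $L\circ\mathcal D$ and $\rho>0$ such that the following hold for all $p=(\xi,\eta)\in P$:
\begin{enumerate}[label=(\Alph*)]
\item\label{A} $\|Df_p^{\pm1}\|\leq K$, and for every $x$ and every bounded sequence $(v_j)_{j\in\Z}$ in $\R^d$,
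\[
\sup_j|v_j|\leq K\sup_j|v_{j+1}-Df_p(f_p^jx)v_j|;
\]
\item\label{B} every $F\in f_p\circ\mathcal G_\rho$ belongs to $\mathcal A(L)$, and for every $l$,
\[
|\sigma_{l,m_0}(F,\Leb)-(\xi_1+\dots+\xi_l)|\leq C/n,\qquad |\sigma_{l,m_0}(F,\nu_F)-(\eta_1+\dots+\eta_l)|\leq C/n.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Take the maps $f=f_p$ defined in \eqref{e:f}, with parameters as in Lemmas~\ref{l:abs1} and~\ref{l:mme1}. Lemma~\ref{l:saddle} gives \ref{A}. By Lemma~\ref{l:stab}, $F$ is Anosov if $\rho$ is small.

Let $(\mu,\beta,O)$ be $(\Leb,\xi,\hat X_p)$ or $(\nu_f,\eta,\hat Y_p)$. The sets $O,f(O),\dots,f^{n-1}(O)$ are disjoint. By Lemmas~\ref{l:abs1} and~\ref{l:mme1}, their union has $\mu$-measure at least $1-Cn^{-11}$. On $O$ we have $Df^n=QD(\beta)Q'$, where $Q,Q'$ preserve $V$ and are $e^{-cn}$-close to $I$. For $x$ outside a set of measure $C/n$, the first $m_0$ iterates of $x$ stay in this union. They then form $j_1=m_0/n+O(1)$ consecutive complete passages through the tower over $O$, and at most two incomplete ones.

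If $\rho$ and $|x'-x|$ are small, then $DF(F^jx')=Df(f^jx)(I+E_j)$ with $\|E_j\|\leq2K^{-3}$ for $0\leq j<m_0$. By \eqref{e:partial}, the errors made during one passage combine into a factor $I+O(ne^{Cn}K^{-3})$. So, for $x$ as above,
\[
DF^{m_0}(x')=M'\,D(\beta)Q_{j_1}\cdots D(\beta)Q_1\,M'',\qquad \|Q_i-I\|\leq Ce^{-cn},
\]
where $M',M''$ and their inverses have norm at most $e^{Cn}$, and all factors preserve $V$. Since $\beta$ is strictly decreasing, $e^{-n(\beta_1+\dots+\beta_l)}\wedge^l(D(\beta)Q_i|_V)$ is $Ce^{-cn}$-close to the orthogonal projection onto $e_1\wedge\dots\wedge e_l$. Such maps preserve the cone of angle $\pi/4$ about this vector, and a product of $j_1$ of them has norm between $2^{-j_1}$ and $2^{j_1}$. Therefore
\[
\tfrac1{m_0}\log\|DF^{m_0}(x')\|_l=\beta_1+\dots+\beta_l+O(1/n).
\]
For the remaining $x$ the left side is $O(1)$, again by \eqref{e:partial}. For the volume we take $x'=x$ and integrate. For the measure of maximal entropy we take $x=h_f(z)$ and $x'=h_F(z)$, which are close by Lemma~\ref{l:stab}, and integrate in $z$.
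\end{proof}

\subsection{Construction I: Nested shears in a tower}

For $W\subset P\times(0,1)^d$, we write $W_p$ for the slice of $W$ over $p$.

\begin{lemma}\label{l:shear}
Let $W\subset P\times(0,1)^d$ be open, and let $b$ be a continuous function on $P$ with $0<b(p)<\Leb(W_p)$. Let $v,w\in V$ and $t_-<0<t_+$ depend smoothly on $p$, with $w\neq0$ and $\langle v,w\rangle=0$. Put
\[
Z=v\langle w,\cdot\rangle,\qquad \pi_+=\frac{-t_-}{t_+-t_-},\qquad\pi_-=1-\pi_+.
\]
For every $\delta>0$ there are a smooth family $\Psi_p\in\mathcal D$ and disjoint open sets $W^\pm\subset W$ such that:
\begin{enumerate}
\item as a map of the torus, $\Psi_p$ is supported in $W_p$, and $D\Psi_p$ is everywhere $\delta$-close to the segment $I+[t_-,t_+]Z$;
\item $D\Psi_p=I+t_\pm Z$ on $W_p^\pm$, and $\Leb(W_p^\pm)>\pi_\pm b(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness of $P$, there is an open set $W'$ with compact closure in $W$ such that $\inf_p\Leb(W'_p)/b(p)>1$. We may take $W'$ to be a finite union of products of open subsets of $P$ with open boxes. Choose a smooth function $0\leq\chi\leq1$ with compact support in $W$ which equals $1$ near $\overline{W'}$.

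The $1$-periodic function equal to $t_+$ on $(0,\pi_+)$ and to $t_-$ on $(\pi_+,1)$ has mean zero. Let $\psi$ be its convolution with a mollifier supported in $[-\delta',\delta']$. Let $\hat\psi$ be the periodic function of mean zero with $\hat\psi''=\psi$. For large $N$, put
\[
H(x)=\frac{\chi(p,x)\,\hat\psi(N\langle w,x\rangle)}{N^2|w|^2},\qquad \mathcal X=(\partial_wH)\,v-(\partial_vH)\,w.
\]
The field $\mathcal X$ is divergence-free and takes values in $V$. Let $\Psi_p$ be its time-one map.

We have $\mathcal X=N^{-1}\chi\hat\psi'(N\langle w,x\rangle)v+O(N^{-2})$ and $D\mathcal X=\chi\psi(N\langle w,x\rangle)Z+O(N^{-1})$. In unit time, both $x$ and $N\langle w,x\rangle$ change by $O(N^{-1})$. As $Z^2=0$, it follows that $D\Psi_p=I+\chi\psi(N\langle w,x\rangle)Z+O(N^{-1})$. This proves the first item.

On $W'_p$ we have exactly $\Psi_p(x)=x+N^{-1}\hat\psi'(N\langle w,x\rangle)v$. Let $W^+$ and $W^-$ be the parts of $W'$ where $N\langle w,x\rangle$ lies, modulo $1$, in $(\delta',\pi_+-\delta')$ and in $(\pi_++\delta',1-\delta')$. As $N\to\infty$, $\Leb(W_p^\pm)\to(\pi_\pm-2\delta')\Leb(W'_p)$ uniformly in $p$. The second item follows if $\delta'$ is small.
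\end{proof}

Given $c_0,C_0>0$, let $\mathcal U\subset GL(d,\R)$ be the open set of products $QDQ'$ in which $D$ preserves $E^u$ and $E^s$, and
\[
\|Q-I\|,\ \|Q'-I\|,\ \|D^{-1}|_{E^u}\|,\ \|D|_{E^s}\|<e^{-c_0n},\qquad\|D^{\pm1}\|<e^{C_0n}.
\]
Such a product has \textit{type $\beta$} if $D=D(\beta)$ and $Q,Q'$ preserve $V$.

\begin{lemma}\label{l:model}
There are $c_0,C_0>0$ with the following property. For all large even $n$, there are a smooth family $\Phi_p\in\mathcal D$, equal to the identity near the boundary of $[0,1]^d$, and open sets $X,Y\subset P\times(0,1)^d$ such that $G_p=L^n\circ\Phi_p$ satisfies:
\begin{enumerate}
\item $DG_p\in\mathcal U$ everywhere, and $DG_p$ has type $\xi$ on $X_p$ and type $\eta$ on $Y_p$;
\item $\Leb(X_p)>1-n^{-11}$ and $\int_{Y_p}J_p\,d\Leb>1-n^{-11}$, where $J_p(y)=e^{-n\Lambda}\,|\det(\partial G_p(y)^u/\partial y^u)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
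Take $c_0$ smaller than all $|\lambda_i|,|\xi_i|,|\eta_i|$ for $(\xi,\eta)\in P$, and take $C_0$ large. We start with $\Phi_p=\id$, $W=P\times(0,1)^d$ and $b=1-n^{-13}$, and we repeat the following operation.

Suppose that $L^nD\Phi_p$ lies in $\mathcal U$ everywhere and equals a constant matrix $M=M(p)$ on $W_p$. Suppose also that $M(I+[t_-,t_+]Z)\subset\mathcal U$ for all $p$. Replace $\Phi_p$ by $\Phi_p\circ\Psi_p$, where $\Psi_p$ comes from Lemma~\ref{l:shear} with $\delta$ small. Then $L^nD\Phi_p$ still lies in $\mathcal U$, is unchanged outside $W_p$, and equals $M(I+t_\pm Z)$ on $W_p^\pm$.

A \textit{move} is this operation with $t_+=1$ and $t_-=1-n^{13}$, after which we continue in $W^+$. It replaces $M$ by $M(I+Z)$ and $b$ by $(1-n^{-13})b$.

\smallskip
\noindent\underline{Step 1.} Put $\delta_-=\Sigma^+\lambda^V-\Sigma^+\xi$ and $\delta_+=\Sigma^+\eta-\Sigma^+\lambda^V$. Define
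\[
\beta=\xi+\delta_-(1,0,\dots,0,-1),\qquad\beta'=\beta+\delta_+(1,0,\dots,0,-1).
\]
We pass from $L^n$ to $D(\beta)$ in $O(n)$ moves. Write $L|_V=\diag(e^{\lambda_i^V})U$, and extend $U$ by the identity on $V'$. The two factors commute, and the eigenvalues of $U$ have modulus one. So $L^n=D(\lambda^V)U^n$ and $\|U^j\|\leq C(1+|j|)^d$.

Both $U^{-2}$ and $\diag(e^{\beta_i-\lambda_i^V})$ belong to $SL(V\cap E^u)\times SL(V\cap E^s)$. Each of them is a product of a fixed number of elementary matrices $E_{ij}(a)=I+ae_i\langle e_j,\cdot\rangle$ of this group, with coefficients smooth in $p$. For the diagonal matrix, use $\diag(a,a^{-1})=\omega(a)\omega(-1)$, where $\omega(a)=E_{12}(a)E_{21}(-a^{-1})E_{12}(a)$. We perform the moves for $U^{-2}$ a total of $n/2$ times, and then the moves for the diagonal matrix $n$ times.

Every matrix on the segments involved has the form $D(\tilde\beta)R$. Here $\tilde\beta$ lies between $\lambda^V$ and $\beta$, the map $R$ preserves $E^u$ and $E^s$, and $\|R^{\pm1}\|\leq n^C$. So these segments lie in $\mathcal U$. We end with $M=D(\beta)$ and $b=1-O(n^{-12})$. If $V\subset E^u$ or $V\subset E^s$, then $\beta=\xi=\eta$ and $J_p=1$ on $W_p$, and we take $X=Y=W$. Otherwise $\delta_\pm>0$ and we continue.

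\smallskip
\noindent\underline{Step 2.} Let $a_1=e^{n\beta_1}$, $a_k=e^{n\beta_k}$ and $\tau_\pm=e^{\pm n\delta_\pm}$. We perform the operation once, with
\[
v=e_1-a_1e_k,\qquad w=e_1+a_1^{-1}e_k,\qquad t_\pm=\tau_\pm-1.
\]
For $\tau=1+t$, the restriction of $D(\beta)(I+tZ)$ to the plane spanned by $e_1,e_k$ is
\[
\begin{pmatrix}a_1\tau&t\\-a_1a_kt&a_k(1-t)\end{pmatrix}
=\begin{pmatrix}1&0\\-a_kt/\tau&1\end{pmatrix}
\begin{pmatrix}a_1\tau&0\\0&a_k/\tau\end{pmatrix}
\begin{pmatrix}1&t/(a_1\tau)\\0&1\end{pmatrix}.
\]
Since $|t|/\tau\leq e^{n\delta_-}$, the off-diagonal entries on the right have modulus at most $e^{n\xi_k}$ and $e^{-n\xi_1}$. So the segment lies in $\mathcal U$. The new matrix has type $\xi$ on $W^-$, and it is a product $QD(\beta')Q'$ of type $\beta'$ on $W^+$. The proportion $\pi_+=(1-\tau_-)/(\tau_+-\tau_-)$ satisfies
\begin{equation}\label{e:prop}
1-\tau_-\leq\pi_+\tau_+\leq1.
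\end{equation}
In particular, $\pi_+$ is exponentially small, and we can take $X=W^-$.

\smallskip
\noindent\underline{Step 3.} As $\Sigma^+\beta'=\Sigma^+\eta$, the method of Step 1 leads from $D(\beta')$ to $D(\eta)$ in $O(n)$ moves. We perform these moves in $W^+$, with each $Z$ replaced by $Q'^{-1}ZQ'$. This gives an open set $Y$ on which the matrix is $QD(\eta)Q'$, with $\Leb(Y_p)>\pi_+(1-O(n^{-12}))$. The map $Q'$ is the identity on $E^u$, and $Q$ does not change unstable components. So $J_p=\tau_+$ on $Y_p$, and \eqref{e:prop} finishes the proof.
\end{proof}

We now define $f_p$. There is a finite union $B$ of closed cubes of a grid such that
\[
B,\ L(B),\ \dots,\ L^{n-1}(B)\ \text{ are disjoint},\qquad n\Leb(B)>1-n^{-11}.
\]
To obtain it, take a large compact subset of the base of a Rokhlin tower and thicken it slightly. Subdivide $B$ into small cubes $B_1,B_2,\ldots\subset[0,1]^d$. Choose numbers $s_1,s_2,\ldots\in[1,2]$ which are linearly independent over $\mathbb Q$, and a large number $N$. On each cell of the grid $(Ns_i)^{-1}\Z^d$ that is contained in $B_i$, put $\varphi_p(x)=(Ns_i)^{-1}\Phi_p(Ns_ix)$. Elsewhere on the torus put $\varphi_p=\id$. Then $\varphi_p\in\mathcal D$, and we set
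\begin{equation}\label{e:f}
f_p=L\circ\varphi_p.
\end{equation}
Let $\hat X_p,\hat Y_p\subset B$ be the unions of the rescaled copies of $X_p,Y_p$ in these cells. We have $f_p^j(B)=L^j(B)$ for $0\leq j\leq n$, and $Df_p^n=L^nD\varphi_p\in\mathcal U$ on $B$. This matrix has type $\xi$ on $\hat X_p$ and type $\eta$ on $\hat Y_p$. An orbit meets $B$ at most once in $n$ steps, so everywhere
\begin{equation}\label{e:partial}
\|(Df_p^j)^{\pm1}\|\leq e^{Cn}\qquad\text{for }0\leq j\leq n.
\end{equation}

\subsection{Hyperbolicity in Construction I}

Let $|y|_*=\max\{|y^u|,|y^s|\}$. Call a map $G\colon\R^d\to\R^d$ a \textit{$\kappa$-saddle} if $y\mapsto(G(y)^u,y^s)$ is a bijection of $\R^d$ and the map
\[
\Gamma_G\colon(G(y)^u,y^s)\mapsto(y^u,G(y)^s)
\]
is $\kappa$-Lipschitz for $|\cdot|_*$. The map $\Gamma_G$ is Shilnikov's cross form of $G$. The property survives composition with translations and conjugation by homotheties. Clearly $L$ is a $\kappa_0$-saddle.

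\begin{lemma}\label{l:saddle}
The matrices in $\mathcal U$ and the maps $G_p$ are $\kappa$-saddles for $\kappa=5e^{-c_0n}$. The maps $f_p$ satisfy \ref{A}.
\end{lemma}

\begin{proof}
Let $v'=QDQ'v$ with $QDQ'\in\mathcal U$. Both $|v^u|$ and $|v'^s|$ are at most $2e^{-c_0n}(|v|+|v'|)$. Hence $\max\{|v^u|,|v'^s|\}\leq\kappa\max\{|v'^u|,|v^s|\}$, which is the claim for matrices. It follows that $y\mapsto(G_p(y)^u,y^s)$ is a local diffeomorphism. It stays at bounded distance from a linear isomorphism, so it is proper and hence a diffeomorphism. The derivative of $\Gamma_{G_p}$ has norm at most $\kappa$, which gives the claim for $G_p$.

Cut an orbit of $f_p$ into passages of length $n$ starting in $B$ and single steps on which $Df_p=L$. The derivative along each piece is a $\kappa_0$-saddle. Let $e$ be the supremum on the right in \ref{A}. By \eqref{e:partial}, the error accumulated along a piece is at most $e'=ne^{Cn}e$. The supremum $S$ of $|v_j|_*$ over the cutting times therefore satisfies $S\leq\kappa_0(S+e')+e'$. Using \eqref{e:partial} at the other times, we get $\sup|v_j|\leq e^{Cn}e\leq Ke$.
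\end{proof}

The next lemma is a version of structural stability in which the dependence on $K$ is explicit. An \textit{orbit} of a sequence of maps $(F_j)_{j\in\Z}$ is a sequence with $x_{j+1}=F_j(x_j)$. From now on, $C_*$ denotes constants which may also depend on $n$ and on the family $\{f_p\}$.

\begin{lemma}\label{l:stab}
Let $\{f_p\}$ satisfy \ref{A}, and put $K'=\lceil4K\rceil$. There are $\rho_1>0$ and $\alpha\in(0,1]$ such that the following hold for all small $\rho\leq\rho_1/(2K)$, all $p\in P$, and all $F,F_j\in f_p\circ\mathcal G_\rho$.
\begin{enumerate}
\item Let $(x_j)$ be a $\rho_1$-pseudo-orbit of $f_p$ in $\T^d$, and let $\|A_j-Df_p(x_j)\|\leq1/(4K)$. For any sequence $(v_j)$ put $\epsilon_j=v_{j+1}-A_jv_j$. Then
\begin{equation}\label{e:local}
|v_0|\leq K\max_{|j|\leq K'}|\epsilon_j|+\tfrac34\max_{|j|\leq K'}|v_j|.
\end{equation}
In particular, $\sup|v_j|\leq4K\sup|\epsilon_j|$ if $(v_j)$ is bounded.
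\item Let $(x_j)$ be an orbit of $(F_j)$, and let $|x'_j-x_j|\leq\rho_1$. Then the same inequalities hold for $v_j=x'_j-x_j$ and $\epsilon_j=x'_{j+1}-F_j(x'_j)$.
\item For $z\in\R^d$, exactly one orbit $(x_j)$ of $(F_j)$ in $\R^d$ stays at bounded distance from $(L^jz)$. It satisfies $|x_j-h_{f_p}(L^jz)|\leq\eps(\rho)\leq\rho_1/3$, where $\eps(\rho)\to0$ as $\rho\to0$.
\item The map $F$ is Anosov, and $h_F^{\pm1}$ are $\alpha$-H\"older on $\T^d$ with constant $C_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\rho_1$ we have $\|A_j-Df_p(f_p^jx_0)\|\leq1/(2K)$ when $|j|\leq K'$. Applying \ref{A} to the sequence $\max\{0,1-|j|/K'\}\,v_j$ gives \eqref{e:local}. For the second item, take for $A_j$ the mean of $DF_j$ on the segment $[x_j,x_j']$, and decrease $\rho_1$ and $\rho$ if necessary.

By the first item, no nonzero vector has a bounded orbit under $DF$. By Ma\~n\'e's theorem \cite{Mane}, the nonwandering set of such a diffeomorphism is hyperbolic. As $F$ preserves volume, it is Anosov.

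In the third item, $y_j=x_j-L^jz$ must solve $y_{j+1}-Ly_j=(F_j-L)(L^jz+y_j)$. The right side is uniformly bounded and $L$ is hyperbolic, so a bounded solution exists by the Schauder--Tychonoff theorem. The homeomorphisms $h_{f_p}^{\pm1}$ depend continuously on $p$, so they are equicontinuous. Hence, for any bounded solution, $h_{f_p}^{-1}(x_j)$ is a pseudo-orbit of $L$ whose errors tend to zero with $\rho$. It stays at bounded distance from $(L^jz)$, so it is uniformly close to $(L^jz)$. This gives the estimate, and uniqueness then follows from the second item.

If $|z-z'|\leq C_*^{-j}$, then by the third item the $F$-orbits of $h_F(z)$ and $h_F(z')$ are $\rho_1$-close at all times in $[-j,j]$. Iterating \eqref{e:local}, we get $|h_F(z)-h_F(z')|\leq C_*(3/4)^{j/K'}$. Conversely, if $|x-x'|\leq(2K)^{-j}$, then the $L$-orbits of $h_F^{-1}(x)$ and $h_F^{-1}(x')$ in $\R^d$ are $C_*$-close at those times. So $|h_F^{-1}(x)-h_F^{-1}(x')|\leq C_*\kappa_0^j$.
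\end{proof}

\subsection{Estimation of the Lebesgue measure in Construction I}

\begin{lemma}\label{l:abs1}
For any subdivision of $B$ and all large $N$, we have $n\Leb(\hat X_p)\geq1-Cn^{-11}$ for all $p\in P$.
\end{lemma}

\begin{proof}
As $N\to\infty$, the total measure of the cells used in \eqref{e:f} tends to $\Leb(B)$. The set $\hat X_p$ occupies the proportion $\Leb(X_p)>1-n^{-11}$ of each cell.
\end{proof}

\subsection{Estimation of the measure of maximal entropy in Construction I}

\begin{lemma}\label{l:mme1}
For any sufficiently fine subdivision of $B$ and all large $N$, we have $n\,\nu_{f_p}(\hat Y_p)\geq1-Cn^{-11}$ for all $p\in P$.
\end{lemma}

\begin{proof}
Choose a continuous $\chi\colon P\times\T^d\to[0,1]$ with compact support in $Y$ such that $\int\chi(p,\cdot)J_p\,d\Leb>1-n^{-11}$ for all $p$. Choose $\delta_0>0$ such that the $\delta_0$-ball about $\zeta$ lies in $Y_p$ whenever $\chi(p,\zeta)>0$. Let $j_0$ be a large integer. It is fixed in Step 1, independently of the subdivision.

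For almost every $z\in B$ and for $|j|\leq j_0$, put $i(j)=i$ if $L^jz\in B_i$, and $i(j)=0$ if $L^jz\notin B$. We call $(i(j))_{|j|\leq j_0}$ the \textit{itinerary} of $z$. The elements of $\mathcal J=\{j:i(j)\neq0\}$ are at least $n$ apart, and $0\in\mathcal J$.

\smallskip
\noindent\underline{Step 1: a model for the conjugacy.} Fix an itinerary. Given phases $\theta=(\theta_j)\in(\T^d)^{\mathcal J}$, consider the recursion
\begin{equation}\label{e:rec}
y_{j+1}=s_{i(j)}^{-1}L\big(\Phi_p(\theta_j+s_{i(j)}y_j)-\theta_j\big)\quad(j\in\mathcal J),\qquad y_{j+1}=Ly_j\quad(j\in\Z\setminus\mathcal J).
\end{equation}
Grouping the $n$ steps that start at each $j\in\mathcal J$, we obtain a sequence of $\kappa_0$-saddles. The contraction principle, applied to their cross forms, gives a unique bounded solution. It depends continuously on $(p,\theta)$. Since $|\Phi_p-\id|\leq1$ and $L$ is hyperbolic, $|y_j|\leq C$. Put $s=s_{i(0)}$ and $\zeta(p,\theta)=\theta_0+sy_0$.

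Let $z$ have this itinerary, and put $y_j'=N(h_{f_p}(L^jz)-L^jz)$. As $|f_p-L|\leq C/N$, we have $|y'_j|\leq C$. Suppose that the points $L^jz$, $|j|\leq j_0$, are farther than $N^{-1/2}$ from the boundaries of all $B_i$. This excludes a set whose measure tends to zero as $N\to\infty$. Then $(y_j')$ satisfies \eqref{e:rec} for $|j|\leq j_0$ with the phases
\[
\theta_j(z)=Ns_{i(j)}\{L^jz\},
\]
where $\{\cdot\}$ denotes the representative in $[0,1)^d$. The saddle property gives $|y_0'-y_0|\leq C\kappa_0^{j_0/n}$. We fix $j_0$ so that this is less than $\delta_0/2$. Then, for such $z$,
\begin{equation}\label{e:inY}
\chi\big(p,\zeta(p,\theta(z))\big)>0\quad\Longrightarrow\quad h_{f_p}(z)\in\hat Y_p.
\end{equation}

\smallskip
\noindent\underline{Step 2: averaging over one phase.} Fix $p$ and all phases except $\theta_0$, which we lift to $\R^d$. Put $a=(L^n\theta_0^u,\theta_0^s)$ and $a'=(G_p(\zeta)^u,\zeta^s)$. Since $sy_0=\zeta-\theta_0$ and $sy_n=G_p(\zeta)-L^n\theta_0$, we have
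\[
a'-a=s\,(y_n^u,y_0^s),\qquad\Gamma_{G_p}(a')-\Gamma_{L^n}(a)=s\,(y_0^u,y_n^s).
\]
Let $\delta$ denote the difference between the quantities belonging to two values of $\theta_0$. The two solutions obey the same recursion for $j<0$ and for $j\geq n$. Let $S$ be the supremum of $\max\{|\delta y_j^u|,|\delta y_{j'}^s|\}$ over the grouped steps $j\to j'$ with $j'\leq0$. The saddle property gives $S\leq\kappa_0\max\{S,|\delta y_0^u|\}$, and so $|\delta y_0^s|\leq|\delta y_0^u|$. Symmetrically, $|\delta y_n^u|\leq|\delta y_n^s|$. Lemma~\ref{l:saddle} now yields
\[
|\delta a'-\delta a|_*\leq\kappa\,(|\delta a'|_*+|\delta a|_*).
\]
Thus $a\mapsto a'$ is injective and $(1+3\kappa)$-Lipschitz. The map $\theta_0\mapsto\zeta$ is therefore injective. It commutes with integer translations, so it is a homeomorphism of the torus. We have $da=e^{n\Lambda}d\theta_0$ and $da'=e^{n\Lambda}J_p(\zeta)\,d\zeta$. Consequently
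\begin{equation}\label{e:avg}
\int_{\T^d}\chi(p,\zeta(p,\theta))\,d\theta_0\geq(1+3\kappa)^{-d}\int_{\T^d}\chi(p,\zeta)J_p(\zeta)\,d\zeta\geq1-2n^{-11}.
\end{equation}

\smallskip
\noindent\underline{Step 3: equidistribution.} Call an itinerary \textit{good} if $i(j)\neq i(0)$ for all $j\neq0$. Periodic points of $L$ have measure zero. So, for a fine subdivision, the points with good itineraries fill a proportion at least $1-n^{-11}$ of $B$.

Let $\Omega$ be the set of points with a given good itinerary. It splits into finitely many pieces, independent of $N$, on which $\{L^jz\}-L^jz$ is constant for each $j\in\mathcal J$. On each piece, a character $\exp(2\pi\sqrt{-1}\sum_jw_j\cdot\theta_j(z))$ with $w_j\in\Z^d$ is a plane wave in $z$ of frequency
\[
N\sum_{j\in\mathcal J}s_{i(j)}(L^j)^{T}w_j.
\]
If $w_0\neq0$, this sum is nonzero, because the $s_i$ are rationally independent and $s_{i(0)}$ occurs only once. By the Riemann--Lebesgue lemma, the integral of such a character over $\Omega$ tends to zero as $N\to\infty$.

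It follows that, for a continuous function of $\theta$, averaging over $\theta_0$ changes its integral along $\theta(z)$, $z\in\Omega$, by $o(1)$. This holds uniformly on compact sets of functions, such as $\{\chi(p,\zeta(p,\cdot))\}_{p\in P}$. By \eqref{e:inY} and \eqref{e:avg},
\[
\Leb\{z\in\Omega:h_{f_p}(z)\in\hat Y_p\}\geq(1-2n^{-11})\Leb(\Omega)-o(1)
\]
uniformly in $p$. Summing over the good itineraries proves the lemma.
\end{proof}

\section{Construction II}\label{s:II}

We now pass from time $m_0$ to infinite time. Put $m_i=2^im_0$. As in Section~\ref{s:I}, the main statement and its consequence come first, and the lemmas follow.

\begin{theorem}\label{t:II}
Let $n$ be large, let $\{f_p\}$ be as in Theorem~\ref{t:I}, and let $\rho>0$ be small enough for Theorem~\ref{t:I} and Lemma~\ref{l:stab}. There is $g\in\mathcal G_\rho$ such that the maps $F_p=f_p\circ g$ satisfy
\[
0\leq\sigma_{l,m_i}(F_p,\mu)-\sigma_{l,m_{i+1}}(F_p,\mu)\leq m_i^{-2/5}
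\]
for all $p\in P$, $i\geq0$, $1\leq l\leq k$ and $\mu\in\{\Leb,\nu_{F_p}\}$.
\end{theorem}

\begin{proof}
Section~\ref{s:random} defines a random $g\in\mathcal G_\rho$ which depends on a small parameter $r_*$. It also defines distinct scales $r_i\leq r_*$ with $1/r_i\in\mathbb N$. Fix $i$, $l$ and the type of measure, and write $m=m_i$, $r=r_i$, $F=F_p$. Define
\begin{equation}\label{e:Delta}
\Delta(x)=\log\frac{\|DF^m(x)\|_l\,\|DF^m(F^{-m}x)\|_l}{\|DF^{2m}(F^{-m}x)\|_l},\qquad \mathcal I(p)=\int\Delta\,d\mu=2m(\sigma_{l,m}-\sigma_{l,2m}).
\end{equation}
Then $0\leq\Delta\leq Cm\log K\leq m^2$. By Lemmas~\ref{l:abs2} and~\ref{l:mme2}, for each $p$,
\begin{equation}\label{e:tail}
\mathbb P\big(\mathcal I(p)>m^{3/5}+5\big)\leq\exp(-r^{-\alpha/2}).
\end{equation}
Items 2 and 3 of Lemma~\ref{l:stab} show that $h_{F_p}(z)$ is $C_*$-Lipschitz in $p$. By \eqref{e:Lip}, $\mathcal I$ is therefore Lipschitz with constant $C_*\exp(|\log r|^5)$. Take a net in $P$ of mesh $\exp(-|\log r|^6)$ with at most $\exp(C|\log r|^6)$ points. Sum \eqref{e:tail} over the net, over $l$, over the two types of measures and over all $i$. The sum is less than $1$ if $r_*$ is small. So there is $g$ for which $\mathcal I(p)\leq m^{3/5}+6\leq2m^{3/5}$ in all cases and for all $p\in P$.
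\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
The functions $p\mapsto\sigma_{l,m_i}(F_p,\mu)$ are continuous, since $h_{F_p}$ is continuous in $p$. By Theorem~\ref{t:II} they converge uniformly as $i\to\infty$, and the limit is within $Cm_0^{-2/5}$ of $\sigma_{l,m_0}(F_p,\mu)$. So $\Theta$ is continuous. Theorem~\ref{t:I}\ref{B} gives $|\Theta(p)-p|\leq C/n$.
\end{proof}

\subsection{Construction II: Random rigid motions at all scales}\label{s:random}

For a skew-symmetric map $S$ of $V$, let $R(S)=(I-S)^{-1}(I+S)\in SO(V)$, extended by the identity on $V'$. Note that $\|R(S)-I\|\leq2\|S\|$. Fix a smooth function $\chi$ on $[0,\infty)$ which equals $1$ on $[0,4]$ and is supported in $[0,5)$.

For $t\in V$, let $\mathcal X_t$ be a divergence-free field with values in $V$ which is linear in $t$, equals $t$ on the ball $B(0,4)$, and is supported in $B(0,5)$. For $t=e_i$ one can take $(\partial_{e_j}H)e_i-(\partial_{e_i}H)e_j$, where $j\neq i$ and $H=\chi(|x|)\langle e_j,x\rangle$. Let $\phi_{t,S}$ be the map $x\mapsto R(\chi(|x|)S)x$ followed by the time-one map of $\mathcal X_t$. This diffeomorphism preserves volume, moves points along $V$, and is supported in $B(0,5)$. If $|t|\leq1$, it equals $R(S)x+t$ on $B(0,3)$.

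Let $1/r_*$ be a large integer, chosen after $n$, $\{f_p\}$ and $\rho$. Put
\[
a_i=\exp(-m_i^{1/2}),\qquad r_i=r_*/\lceil\exp(m_i^{1/4})\rceil.
\]
For each level $i\geq0$ and each $q\in r_i\Z^d/\Z^d$, choose $\omega_{i,q}=(t,S)$ uniformly from $\{|t|\leq a_i,\ \|S\|\leq a_i\}$. All choices are independent. Let $g_{i,q}\in\mathcal D$ be given by $q+r_i\phi_{t,S}((x-q)/r_i)$ on $B(q,5r_i)$, and by the identity elsewhere on the torus. Let $g_i$ be the composition of all $g_{i,q}$ in a fixed order, and let
\[
g=g_0\circ g_1\circ g_2\circ\cdots.
\]
Only boundedly many factors of $g_i$ act near any given point. Hence $\|D^j(g_i-\id)\|\leq C_ja_ir_i^{1-j}$ for $j\geq0$. These bounds are summable in $i$ for every $j$, so the composition converges in $C^\infty$. For large $n$ and $r_*\leq\rho$ we get
\[
g\in\mathcal G_\rho,\qquad\|D^2g\|\leq1/r_*.
\]
This remains true if some factors are omitted, or if one factor $g_{i,q}$ is replaced by a translation along $V$ of length at most $5a_ir_i$. The factors of levels $\geq i$ together move points by at most $Ca_ir_i<r_i/2$.

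For small $r_*$, the map $F=f_p\circ g$ satisfies $\|DF^{\pm1}\|\leq2K$ and $\|D^2F\|\leq2K/r_*$. Since $m\leq|\log r|^4$, the Lipschitz constant of $\Delta$ as a function of $(p,x)$ is at most
\begin{equation}\label{e:Lip}
C_*r_*^{-1}(2K)^{Cm}\leq\exp(|\log r|^5).
\end{equation}

It remains to prove \eqref{e:tail}. We fix $p$, $l$ and the level $i$, which we drop from the notation. We condition on the parameters of all other levels. Let $F^\circ$ be the map $F$ with the factors of level $i$ omitted. To each $z\in\T^d$ we attach a non-random point $z^\circ$ and a random \textit{test orbit} $(x_j)$, and we define a time $T\geq m$.
\begin{itemize}
\item For the volume, let $T=m$, $z^\circ=z$ and $x_j=F^j(z)$.
\item For the measure of maximal entropy, let $T=\lceil r^{-\alpha/8}\rceil$ and $z^\circ=h_{F^\circ}(z)$. Let $(x_j)$ be the orbit given by item 3 of Lemma~\ref{l:stab} for the maps $F_j=F$ if $|j|\leq T$, and $F_j=F^\circ$ if $|j|>T$. By item 2 of that lemma,
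\begin{equation}\label{e:near}
|x_j-(F^\circ)^jz^\circ|\leq4K\sup|F-F^\circ|\leq CK^2ar\leq r/2.
\end{equation}
\end{itemize}
In both cases, uniqueness implies that $x_j$ is continuous in $z$ and in the parameters. We say that $z$ \textit{returns} if $\dist(x_j,x_0)\leq8r$ for some $0<|j|\leq T$.

\begin{lemma}\label{l:cancel}
In both cases and for every $z$, the probability that $z$ does not return and $\Delta(x_0)>m^{3/5}+1$ is at most $m^{-2}$.
\end{lemma}

\begin{proof}
Choose a grid point $q$ within $r$ of $z^\circ$, and fix all parameters except $\omega_q=(t,S)$. Write $F=F'\circ g_q\circ g''$ and $R=R(S)$. The point $y=g''(x_0)$ lies in $B(q,2r)$. So $Dg_q(y)=R$ and $g_q(y)=y+rs$, where
\begin{equation}\label{e:s}
s=t+(R-I)(y-q)/r\in V,\qquad|s|\leq5a.
\end{equation}
Consider only those $(t,S)$ for which $z$ does not return. Let $\mathcal S$ be the set of the resulting values of $s$; it is $\sigma$-compact. For $0<|j|\leq T$, the point $g''(x_j)$ lies outside the support of $g_q$. Hence
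\[
x_{j+1}=F'(g''(x_j))\quad(0<|j|\leq T),\qquad x_1=F'(g''(x_0)+rs).
\]
These equations involve $(t,S)$ only through $s$. For the volume, $x_0$ is fixed. For the measure of maximal entropy, item 2 of Lemma~\ref{l:stab} shows that the test orbits belonging to $s$ and $s'$ differ by at most $8K^2r|s-s'|$. So in both cases $(x_j)_{|j|\leq m}$ is a continuous function of $s\in\mathcal S$ alone, and $y/r$ is $16K^2$-Lipschitz in $s$.

It follows that the matrices $A=D(F^{m-1}\circ F')(y+rs)$ and $A'=D(g''\circ F^m)(x_{-m})$ depend only on $s$. We have $DF^{2m}(x_{-m})=ARA'$. Since $R$ is an isometry and $Dg''$ is close to $I$,
\[
\Delta(x_0)\leq1+\log\frac{\|A\|_l\|A'\|_l}{\|ARA'\|_l}.
\]
Put $\eps=\exp(-m^{3/5})$, and call $(s,S)$ \textit{bad} if $\|ARA'\|_l<\eps\|A\|_l\|A'\|_l$. The singular value decomposition gives decomposable unit $l$-vectors $w,w'$, depending only on $s$, such that
\[
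\|ARA'\|_l\geq\|A\|_l\|A'\|_l\,|\langle(\wedge^lR)w,w'\rangle|.
\]
The function $\det(I-S)^l\langle(\wedge^lR(S))w,w'\rangle$ is a polynomial in $S$ of degree at most $k^2$. It is nonzero, because $SO(V)$ acts transitively on $l$-planes and the image of $R$ is dense in $SO(V)$. By compactness of the set of pairs $(w,w')$, its maximum modulus on $\{\|S\|\leq1\}$ is at least $c$.

The Remez inequality \cite{BG} says that a polynomial of degree at most $j$ on a convex body is smaller in modulus than $\eps$ times its maximum modulus on a proportion at most $C\eps^{1/j}$ of the body. By Fubini's theorem, the bad pairs $(s,S)$ have measure at most $C\eps^c$. For fixed $S$, equation \eqref{e:s} expresses $t$ as a $2$-Lipschitz function of $s$, since $32aK^2\leq1$. So the corresponding pairs $(t,S)$ also have measure at most $C\eps^c$. Their probability is at most $Ca^{-k^2}\eps^c\leq m^{-2}$.
\end{proof}

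We will combine this lemma with McDiarmid's inequality \cite{McD}. If a function of independent variables changes by at most $b_q$ when only the $q$-th variable changes, then it exceeds its mean by more than $1$ with probability at most $\exp(-2/\sum b_q^2)$.

\subsection{Estimation of $\lambda_{abs}$ in Construction II}

\begin{lemma}\label{l:abs2}
If $r_*$ is small, then \eqref{e:tail} holds for $\mu=\Leb$ at every level.
\end{lemma}

\begin{proof}
We first bound the measure of the returning points, for any values of the parameters. Fix $j\geq1$. Put $\varrho=K^{-6}r_*$ and $\Xi(x)=F^j(x)-x\in\T^d$. If $\Xi(x)\in B(0,\varrho)$, then the periodic repetition of $x,\dots,F^{j-1}x$ is a $\rho_1$-pseudo-orbit of $f_p$. Let $A_\iota=DF(F^\iota x)$ for $0\leq\iota<j$. By Lemma~\ref{l:stab}, the operator $\mathcal L\colon(v_\iota)\mapsto(v_{\iota+1}-A_\iota v_\iota)$ on $j$-periodic sequences has an inverse of norm at most $4K$ for the supremum norm. Also
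\[
|\det\mathcal L|=|\det(DF^j(x)-I)|=|\det D\Xi(x)|.
\]
So $\Xi$ is a finite covering over $B(0,\varrho)$.

Differentiate along an inverse branch of $\Xi$ in a unit direction, and denote this derivative by a dot. The derivatives $v_\iota$ of the points $F^\iota x$, $0\leq\iota<j$, solve $\mathcal Lv=0$ except for one error of size $1$ per period. By Lemma~\ref{l:stab} they are bounded by $4K$. By \eqref{e:local}, the bound improves by a factor $3/4$ with every $K'+1$ steps away from that error. Thus $\sum|v_\iota|\leq CK^2$. The derivative of $\log|\det D\Xi|$ therefore has modulus
\[
|\mathrm{tr}(\mathcal L^{-1}\dot{\mathcal L})|\leq CK\sum_\iota\|\dot A_\iota\|\leq CK\,\|D^2F\|\sum_\iota|v_\iota|\leq CK^4/r_*.
\]
Hence the Jacobian of each inverse branch varies on $B(0,\varrho)$ by at most a factor $2$. This gives
\[
\Leb\{x:\dist(F^jx,x)\leq8r\}\leq2(8r/\varrho)^d.
\]
By invariance, the same holds for $-j$. So the returning points have measure at most $4m(8K^6e^{-m^{1/4}})^d\leq m^{-2}$. Since $\Delta\leq m^2$, Lemma~\ref{l:cancel} gives $\mathbb E\,\mathcal I\leq m^{3/5}+3$.

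A change of $\omega_q$ can affect $\Delta(z)$ only if $F^jz\in B(q,6r)$ for some $|j|\leq m$. So it changes $\mathcal I$ by at most $b_q=Cm^3r^d$. Then $\sum b_q^2\leq Cm^6r^d\leq r^{\alpha/2}$, and McDiarmid's inequality gives \eqref{e:tail}.
\end{proof}

\subsection{Estimation of $\lambda_{mme}$ in Construction II}

\begin{lemma}\label{l:mme2}
If $r_*$ is small, then \eqref{e:tail} holds for $\mu=\nu_F$ at every level.
\end{lemma}

\begin{proof}
Let $\mathcal I'=\int\Delta(x_0(z))\,dz$. For $|j|\leq T$, the test orbit is an $F$-orbit which is $\rho_1$-close to the $F$-orbit of $h_F(z)$. By \eqref{e:local}, $|x_0-h_F(z)|\leq C_*(3/4)^{T/K'}$. With \eqref{e:Lip}, this gives $|\mathcal I-\mathcal I'|\leq1$.

If $z$ returns at time $j$, then \eqref{e:near} and the H\"older property of $h_{F^\circ}^{-1}$ give $\dist(L^jz,z)\leq C_*r^\alpha$. The endomorphism $L^j-I$ preserves $\Leb$. So the returning points have measure at most $C_*Tr^\alpha\leq m^{-2}$, and Lemma~\ref{l:cancel} gives $\mathbb E\,\mathcal I'\leq m^{3/5}+3$.

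Suppose that $(F^\circ)^jz^\circ\notin B(q,7r)$ for all $|j|\leq T$. By \eqref{e:near}, the test orbit is still an orbit after any change of $\omega_q$. By uniqueness it is still the test orbit of $z$, and $\Delta(x_0)$ does not change. So a change of $\omega_q$ changes $\mathcal I'$ by at most
\[
b_q=m^2(2T+1)\,\nu_{F^\circ}(B(q,7r)).
\]
The balls $B(q,7r)$ have bounded overlap. Each has $\nu_{F^\circ}$-measure at most $C_*r^\alpha$, since $h_{F^\circ}^{-1}$ is H\"older. Hence $\sum b_q^2\leq C_*m^4T^2r^\alpha\leq r^{\alpha/2}$, and McDiarmid's inequality gives \eqref{e:tail}.
\end{proof}

\section{The obstruction for repeated exponents}\label{s:rigid}

Let $f$ be as in Theorem~\ref{thmB}, and let $\mu\in\{\Leb,\nu_f\}$ be the measure whose positive exponents all equal $\chi$. Let $E_f^u,E_f^s$ be the invariant bundles of $f$. The map $H=h_f^{-1}\colon\R^d\to\R^d$ sends the unstable and stable leaves of $f$ to the cosets of $E^u$ and $E^s$. In this section constants may depend on $f$.

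\begin{proof}[Proof of Theorem~\ref{thmB}]
Lemma~\ref{l:structure} provides a quotient space $\mathcal Q$ of dimension $k\geq1$. By Lemma~\ref{l:high} if $k\geq2$, and by Lemma~\ref{l:one} if $k=1$, some positive exponent of $L$ is an exponent of every ergodic measure of $f$. Applying this to $\mu$, we see that this exponent is $\chi$.
\end{proof}

\subsection{An invariant transverse structure}

\begin{lemma}\label{l:structure}
There are $q\geq1$ and an $L^q$-invariant subspace $E_0\subsetneq E^u$ with the following property. Let $\pi\colon\R^d\to\mathcal Q=\R^d/(E^s\oplus E_0)$ be the projection, and let $k=\dim\mathcal Q$. Then $\pi\circ H=\vartheta\circ\Pi$, where $\Pi\colon\R^d\to\R^k$ is a $C^1$ submersion and $\vartheta\colon\R^k\to\mathcal Q$ is a homeomorphism. Moreover, for a dense set of $v\in\mathcal Q$, the map $\tau_v(x)=\vartheta^{-1}(\vartheta(x)+v)$ is a conformal $C^1$ diffeomorphism of $\R^k$.
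\end{lemma}

\begin{proof}
\underline{Step 1.} The bundle $E_f^s$ is $C^1$; this observation goes back to Hirsch and Pugh. Indeed, let $\sigma_1\geq\dots\geq\sigma_u$ be the singular values of $Df^j|_{E_f^u}$ at a point. As $f$ preserves volume and $\dim E^s_f=1$, we have $\|Df^j|_{E_f^s}\|\leq C(\sigma_1\cdots\sigma_u)^{-1}$. So
\[
\|Df^j|_{E_f^s}\|\,\|(Df^j|_{E_f^u})^{-1}\|\,\|Df^j\|\leq C\sigma_u^{-u}\to0
\]
uniformly. This is the hypothesis of the $C^1$ section theorem \cite[Theorem 3.5]{HPS}. In particular, stable holonomies are $C^1$.

\smallskip
\noindent\underline{Step 2.} Since $\mu$ has a single positive exponent, \cite[Theorem 2.5 and Corollary 2.6]{KS}, applied to $f^{-1}$, give the following. On a union of unstable leaves of full measure there is a measurable family of $C^1$ diffeomorphisms $W^u(x)\to E_f^u(x)$. In these charts $f$ is linear, and two charts on the same leaf differ by an affine map. So almost every leaf is an affine space, and $f$ respects parallel transport.

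Let $\mathbf P_x$ be the projective space of the dual of $E_f^u(x)$. Fix a Markov partition, and call the local stable and unstable leaves in its rectangles \textit{plaques}. Consider measurable families of probability measures $\mathfrak m_x$ on $\mathbf P_x$ which are parallel along unstable plaques, modulo null sets. Such families exist: transport the round measures to $x$ from the other points of its plaque, and average with respect to the conditional measure of $\mu$. They form a convex weak-$*$ compact set. This set is preserved by $f$, because $f^{-1}$ maps unstable plaques into unstable plaques. So it contains an $f$-invariant family $(\mathfrak m_x)$.

Now trivialize $E_f^u$ on each rectangle by bounded frames which are invariant under the derivatives of the stable holonomies. Then the cocycle $Df|_{E_f^u}$ and its dual are constant on stable plaques. We use Ledrappier's theorem \cite{Led} (see also \cite{AV}). It concerns a log-integrable linear cocycle whose exponents all coincide, and which is measurable for a generating $\sigma$-algebra $\mathcal B$ with $f^{-1}\mathcal B\subset\mathcal B$. It states that every invariant family of probability measures on the projective fibers is then $\mathcal B$-measurable modulo null sets. Thus $(\mathfrak m_x)$ is invariant under holonomy along stable plaques.

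The iterates of plaques exhaust almost every leaf. So there is a set of full measure on which $(\mathfrak m_x)$ is parallel along entire unstable leaves and is holonomy invariant along entire stable leaves.

\smallskip
\noindent\underline{Step 3.} The two foliations identify $\R^d$ with the product of an unstable leaf and a stable leaf. The lift of $\mu$ is equivalent to a product measure of full support. For $\Leb$ this follows from absolute continuity, and for $\nu_f$ it follows from the conjugacy. By Fubini's theorem we can choose an unstable leaf, identified affinely with $\R^u$, almost all of whose points belong to the set of full measure from Step 2. Let $\Pi_0\colon\R^d\to\R^u$ be the projection to this leaf along stable leaves. It is a $C^1$ submersion. For almost every $x$, the measure $\mathfrak m_x$ is the pullback by $D\Pi_0(x)$ of one fixed measure $\mathfrak m$ on the projective space of $(\R^u)^*$.

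The map $f$ and the integer translations permute the stable leaves, so they induce $C^1$ diffeomorphisms of $\R^u$. The derivatives of these diffeomorphisms preserve $\mathfrak m$ at a dense set of points, hence at all points.

Let $k$ be the least dimension of a subspace of $(\R^u)^*$ of positive $\mathfrak m$-measure. Distinct $k$-dimensional subspaces meet in null sets, so finitely many of them have the largest measure. Each of our diffeomorphisms permutes these subspaces. By continuity, the permutation does not depend on the point. So there is $q$ such that $f^q$ and $q\Z^d$ preserve one of them, say $\mathcal Y$.

The restriction of $\mathfrak m$ to $\mathcal Y$ vanishes on proper subspaces. By Furstenberg's lemma \cite[Corollary 3.2.2]{Zimmer}, its stabilizer in $PGL(\mathcal Y)$ is compact, and hence preserves a conformal structure. Thus $f^q$ and $q\Z^d$ permute the cosets of the annihilator $\mathcal Y^\perp\subset\R^u$. They act on $\R^u/\mathcal Y^\perp\cong\R^k$ by $C^1$ diffeomorphisms which are conformal for a suitable Euclidean metric. Let $\Pi$ be $\Pi_0$ followed by the projection to this quotient.

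\smallskip
\noindent\underline{Step 4.} The map $H$ induces a homeomorphism $\R^u\to\R^d/E^s\cong E^u$. It conjugates the action of $q\Z^d$ to a dense group of translations. It carries the cosets of $\mathcal Y^\perp$ to the classes of a closed equivalence relation. This relation is invariant under a dense group of translations, hence under all translations. So its classes are the cosets of a closed connected subgroup, that is, of a subspace $E_0$. This subspace is $L^q$-invariant, and $H$ induces the required homeomorphism $\vartheta$.
\end{proof}

\subsection{The transverse exponents}

\begin{lemma}\label{l:high}
If $k\geq2$, then some positive exponent of $L$ is an exponent of every ergodic measure of $f$.
\end{lemma}

\begin{proof}
A conformal $C^1$ diffeomorphism of $\R^k$ is a similarity. For $k=2$ this follows from complex analysis, and for $k\geq3$ it is Liouville's theorem \cite{Hartman}. By density, every $\tau_v$ is a similarity. For $v\neq0$ it has no fixed point, so it is an isometry. The maps $\tau_v$ commute and act transitively, so $|\tau_v(x)-x|$ does not depend on $x$. Hence they are translations, and $\vartheta$ is affine.

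Therefore $\pi\circ H$ is a $C^1$ submersion with periodic derivative, and it semiconjugates $f^q$ to the action of $L^q$ on $\mathcal Q$. So a quotient of the cocycle $Df^q$ is continuously conjugate to this constant expanding map. The lemma follows.
\end{proof}

\begin{lemma}\label{l:one}
The same conclusion holds if $k=1$.
\end{lemma}

\begin{proof}
After doubling $q$, we may assume that $L^q$ acts on $\mathcal Q\cong\R$ as multiplication by $e^\lambda$. Here $\lambda/q$ is a positive exponent of $L$. Put $g=f^q$ and $\ell=\pi\circ H$, so that $\ell\circ g=e^\lambda\ell$. The level sets of $\ell$ are the fibers of $\Pi$. They form a $g$-invariant, $\Z^d$-periodic $C^1$ foliation.

Choose a smooth periodic vector field $\mathcal X$ transverse to this foliation, along which $\ell$ increases. Define a continuous function $\phi$ on $\T^d$ by $Dg\,\mathcal X(x)=e^{\phi(x)}\mathcal X(gx)$ modulo the tangent space of the foliation. Let $\phi_j=\sum_{i<j}\phi\circ g^i$. Let $\phi_-\leq\phi_+$ be the extreme values of the integral of $\phi$ over $g$-invariant probability measures. It suffices to prove that $\phi_-=\phi_+=\lambda$.

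For $0<t\leq1$, let $w(x,t)$ be the time that the flow of $\mathcal X$ needs to go from $x$ to the level $\ell(x)+t$. This function is positive, continuous and periodic in $x$, and it tends to zero uniformly as $t\to0$. The change of $\Pi$ along this piece of trajectory depends only on $\ell(x)$ and $t$. As $\Pi$ is a $C^1$ submersion, we obtain
\begin{gather*}
w(x,t)\leq C\,w(y,t)\quad\text{if }\ell(x)=\ell(y)\text{ and }|H(x)-H(y)|\leq1,\\
w(gx,e^\lambda t)/w(x,t)\to e^{\phi(x)}\quad\text{uniformly as }t\to0.
\end{gather*}
Multiplying the second relation along an orbit, we get, uniformly in $x$,
\begin{equation}\label{e:width}
\phi_j(x)=-\log w(x,e^{-j\lambda})+o(j).
\end{equation}
Let $\mathcal N(x)$ be the set of points $y$ such that $H(y)-H(x)$ lies in the unit ball of $E_0$. By the first relation and \eqref{e:width}, $\phi_j(y)=\phi_j(x)+o(j)$ uniformly for $y\in\mathcal N(x)$.

We claim that $H(g^j\mathcal N(x))$ is $Ce^{-cj}$-dense in $\T^d$. Every nonconstant monic integer factor of the characteristic polynomial of $L^q$ has a root inside the unit circle, and there is only one such root. So this polynomial is irreducible. As $\dim E_0=u-1\geq1$, it follows that no nonzero integer covector annihilates $E_0$, and that $E_0$ has a basis with algebraic coordinates. Combine the basis vectors with real algebraic coefficients which are linearly independent over the field generated by these coordinates. This gives $v\in E_0$ with algebraic, rationally independent coordinates. Liouville's inequality yields $|\mathbf n\cdot v|\geq c|\mathbf n|^{-C}$ for $\mathbf n\in\Z^d\setminus\{0\}$. By the Fourier expansion of a bump function, segments of length $R$ parallel to $v$ are then $CR^{-c}$-dense in $\T^d$. The set $H(g^j\mathcal N(x))$ contains such a segment of exponential length, which proves the claim.

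Fix a small $\eps>0$ and put $j'=\lfloor\eps j\rfloor$. Choose $x$ and $x'$ with $\phi_j(x)\geq j\phi_+$ and $\phi_{j'}(x')\leq j'\phi_-$. Choose $y\in\mathcal N(x)$ such that $H(g^jy)$ is $Ce^{-cj}$-close to $H(g^{j'}x')$ in $\T^d$. Since $\eps$ is small, $\dist(g^{j-i}y,g^{j'-i}x')=o(1)$ uniformly for $0\leq i\leq j'$. Also $\phi_i\leq i\phi_++o(i)$ uniformly. Therefore
\[
j\phi_+-o(j)\leq\phi_j(y)\leq(j-j')\phi_++j'\phi_-+o(j),
\]
and so $\phi_-=\phi_+$.

Thus $\phi_j/j\to\phi_+$ uniformly, and \eqref{e:width} gives $w(x,e^{-j\lambda})=e^{-j\phi_++o(j)}$ uniformly. Cutting a piece of trajectory at equally spaced levels of $\ell$, we get $w(x,1)=e^{j\lambda-j\phi_++o(j)}$. Hence $\phi_+=\lambda$.
\end{proof}

\begin{thebibliography}{BKRH22}

\bibitem[AV10]{AV}
Artur Avila and Marcelo Viana.
\newblock Extremal Lyapunov exponents: an invariance principle and applications.
\newblock {\em Invent. Math.}, 181:115--178, 2010.

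\bibitem[BG73]{BG}
Yuri Brudnyi and Michael Ganzburg.
\newblock On an extremal problem for polynomials in $n$ variables.
\newblock {\em Math. USSR Izv.}, 7:345--356, 1973.

\bibitem[BKRH22]{BKRH}
Jairo Bochi, Anatole Katok, and Federico Rodriguez~Hertz.
\newblock Flexibility of Lyapunov exponents.
\newblock {\em Ergodic Theory Dynam. Systems}, 42:554--591, 2022.

\bibitem[Bow75]{Bowen}
Rufus Bowen.
\newblock {\em Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, volume 470 of {\em Lecture Notes in Math.}
\newblock Springer, 1975.

\bibitem[Caw93]{Cawley}
Elise Cawley.
\newblock The Teichm\"uller space of an Anosov diffeomorphism of $T^2$.
\newblock {\em Invent. Math.}, 112:351--376, 1993.

\bibitem[CG$^+$26]{Carlon}
Mahina Carlon, Elian Gal-On, Patrick Lu, Aiden Novick, and Jack Thielen, with Caleb Dilsavor.
\newblock Extensions of a flexibility result for smooth expanding maps of the circle.
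\newblock {\em arXiv:2612.36562}, 2026.

\bibitem[CS22]{CS}
Pablo Carrasco and Radu Saghin.
\newblock Extended flexibility of Lyapunov exponents for Anosov diffeomorphisms.
\newblock {\em Trans. Amer. Math. Soc.}, 375:3411--3449, 2022.

\bibitem[Erc19a]{E1}
Alena Erchenko.
\newblock Flexibility of Lyapunov exponents for expanding circle maps.
\newblock {\em Discrete Contin. Dyn. Syst.}, 39:2325--2342, 2019.

\bibitem[Erc19b]{E}
Alena Erchenko.
\newblock Flexibility of Lyapunov exponents with respect to two classes of measures on the torus.
\newblock {\em arXiv:1909.11457}, 2019.

\bibitem[GS01]{GoSch}
Michael Goldstein and Wilhelm Schlag.
\newblock H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions.
\newblock {\em Ann. of Math. (2)}, 154:155--203, 2001.

\bibitem[GS20]{GanShi}
Shaobo Gan and Yi Shi.
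\newblock Rigidity of center Lyapunov exponents and $su$-integrability.
\newblock {\em Comment. Math. Helv.}, 95:569--592, 2020.

\bibitem[Har58]{Hartman}
Philip Hartman.
\newblock On isometries and on a theorem of Liouville.
\newblock {\em Math. Z.}, 69:202--210, 1958.

\bibitem[HPS77]{HPS}
Morris Hirsch, Charles Pugh, and Michael Shub.
\newblock {\em Invariant manifolds}, volume 583 of {\em Lecture Notes in Math.}
\newblock Springer, 1977.

\bibitem[KH95]{KH}
Anatole Katok and Boris Hasselblatt.
\newblock {\em Introduction to the modern theory of dynamical systems}.
\newblock Cambridge University Press, 1995.

\bibitem[KQ24]{KQ}
Tamara Kucherenko and Anthony Quas.
\newblock Realization of Anosov diffeomorphisms on the torus.
\newblock {\em arXiv:2407.03184}, 2024.

\bibitem[KS17]{KS}
Boris Kalinin and Victoria Sadovskaya.
\newblock Normal forms for non-uniform contractions.
\newblock {\em J. Mod. Dyn.}, 11:341--368, 2017.

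\bibitem[Led86]{Led}
Fran\c{c}ois Ledrappier.
\newblock Positivity of the exponent for stationary sequences of matrices.
\newblock In {\em Lyapunov exponents (Bremen, 1984)}, volume 1186 of {\em Lecture Notes in Math.}, pages 56--73. Springer, 1986.

\bibitem[LY91]{LY}
Fran\c{c}ois Ledrappier and Lai-Sang Young.
\newblock Stability of Lyapunov exponents.
\newblock {\em Ergodic Theory Dynam. Systems}, 11:469--484, 1991.

\bibitem[Ma\~n77]{Mane}
Ricardo Ma\~n\'e.
\newblock Quasi-Anosov diffeomorphisms and hyperbolic manifolds.
\newblock {\em Trans. Amer. Math. Soc.}, 229:351--370, 1977.

\bibitem[McD89]{McD}
Colin McDiarmid.
\newblock On the method of bounded differences.
\newblock In {\em Surveys in combinatorics, 1989}, pages 148--188. Cambridge University Press, 1989.

\bibitem[M\v{S}99]{MS}
Stefan M\"uller and Vladim\'{\i}r \v{S}ver\'ak.
\newblock Convex integration with constraints and applications to phase transitions and partial differential equations.
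\newblock {\em J. Eur. Math. Soc.}, 1:393--422, 1999.

\bibitem[Sad05]{Sad}
Victoria Sadovskaya.
\newblock On uniformly quasiconformal Anosov systems.
\newblock {\em Math. Res. Lett.}, 12:425--441, 2005.

\bibitem[Zim84]{Zimmer}
Robert Zimmer.
\newblock {\em Ergodic theory and semisimple groups}.
\newblock Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
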